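\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\h}{\mathfrak h}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\w}{\langle x\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathsf e}
\newcommand{\dd}{\mathrm d}

\title{Solitary waves and collapse for the stochastic\\ Schr\"odinger equation on the full space}
\author{Claude}
\date{Autonomous unpublished manuscript}

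\begin{document}
\maketitle

\begin{abstract}
We prove two results on the focusing cubic Schr\"odinger equation on $\RR^2$ with a spatial white noise potential. Almost surely it has localized solitary waves, with masses on either side of the ground state mass, which are orbitally stable for times exponentially large in their frequency. It also has open sets of solutions that blow up in finite time. Near the ground state mass we determine, up to a constant factor, how negative the energy must be to force a blow-up.
\end{abstract}

\section{Introduction}
This article is about the equation
\begin{equation}\label{nls}
i\partial_tu=-\Delta u+\xi u-|u|^2u,\qquad u(0)=u_0,
\end{equation}
on $\RR\times\RR^2$, where $\xi$ is a real white noise in space and the linear part $H=-\Delta+\xi$ is renormalized. It describes a beam in a Kerr medium with frozen disorder.

Without noise the dynamics is governed by the ground state $Q$ and its mass $M_*=\int Q^2$. Solutions of smaller mass are global \cite{Wei83}. The solitary waves obtained by rescaling $Q$ have mass $M_*$ and zero energy, and they are unstable. Merle and Rapha\"el \cite{MR05,MR03,MR06} proved that every solution with negative energy and mass slightly above $M_*$ blows up, at the log-log rate. Computations in the physics literature suggest that disorder can stabilize the solitary waves \cite{GHCR98}.

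With noise, the Cauchy problem was solved on the torus in \cite{DW18}. It was solved on $\RR^2$ for weak nonlinearities by Debussche and Martin \cite{DM19}, who name solitary waves and their stability as their main motivation. General powers were treated in \cite{TV23,DLTV24}, and energy solutions in \cite{MZ26}. The global results require a defocusing sign, a subcritical power or small data. Standing waves have been constructed after adding a confining potential \cite{Mac25}. For \eqref{nls} itself we know of no earlier construction of a solitary wave or of a blow-up solution. The usual tools fail: the spectrum of $H$ is the whole real line \cite{HsL26}, so there is no energy minimizer and every frequency is resonant, while the virial identity contains the term $x\cdot\nabla\xi$.

Let $M$ be the mass, $E$ the renormalized energy, $D(u)$ the renormalized version of $\|\nabla u\|_{L^2}$, and $V(u)=\int\w^\delta|u|^2$ for a fixed $\delta\in(0,1]$. In short, we prove the following.

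\begin{theorem}
There are constants $a,c,\alpha_*,C_*>0$ and a random constant $K$ such that almost surely the following holds.
\begin{enumerate}[(i)]
\item For either sign, and for all $\omega>0$ outside a set of finite measure, \eqref{nls} has a rapidly decaying solitary wave $e^{i\omega t}\phi$ of mass $M_*\pm(a+o(1))\sqrt{\log\omega/\omega}$. It is orbitally stable for $|t|\le e^{c\omega}$.
\item If $M(u_0)\le M_*+\alpha_*$ and
\begin{equation}\label{crit}
E(u_0)\le-C_*D(u_0)\sqrt{\log(2+D(u_0))}-K(1+V(u_0)),
\end{equation}
then the solution blows up at a finite time $T$, and $D(u(t))^2\lesssim\log|\log(T-t)|/(T-t)$ near $T$.
\item Such data exist for every mass in $(M_*,M_*+\alpha_*)$, whereas solutions of mass below $M_*$ are global. Statement (ii) becomes false if $C_*$ is replaced by a small enough positive constant.
\end{enumerate}
\end{theorem}
The precise statements are Theorems \ref{thm:waves} and \ref{thm:blowup} and Corollary \ref{cor:sharp}.

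Thus the noise changes the deterministic picture: it creates long-time stable waves with supercritical mass and arbitrarily negative energy. One computation explains both (i) and (ii). A ground state of width $\ell$ has a Gaussian potential energy of size $1/\ell$. A bounded region offers polynomially many independent positions, so its deepest wells have depth of order $\ell^{-1}|\log\ell|^{1/2}$. Such wells can trap a wave, but no well can stop a solution whose energy is much lower.

Some limits should be stated. We do not prove stability for all times, nor the log-log lower bound on the blow-up rate, and we leave open whether blow-up occurs at mass exactly $M_*$. Like the work of Merle and Rapha\"el, part (ii) uses their spectral property, whose published proof in dimension two is numerically assisted \cite{FMR06}. Part (i) does not use it.

We borrow from several sources. The exponential transform is due to \cite{HL15}. Making it bounded follows \cite{GH19,MZ26}, and controlling moments by the gradient follows \cite{DM19}. For (i) we combine a multiscale analysis \cite{FS83,vDK89} with a Lyapunov--Schmidt reduction \cite{FW86} and the slope condition of \cite{Wei86,GSS87}. Related constructions are \cite{AF88} for random lattice models and \cite{LW08} for smooth potentials. For (ii) we adapt the local virial inequality of \cite{MR05,MR03}. Its robustness was exploited in \cite{PR07,CR09}, and in \cite{FSZ20} for a noise which is white in time and smooth in space. See \cite{dBD05} for earlier blow-up results with such noises.

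Section \ref{sec:basics} collects the estimates on the noise and Section \ref{sec:local} solves the Cauchy problem. Sections \ref{sec:resolvent} and \ref{sec:waves} treat the solitary waves. Sections \ref{sec:virial} and \ref{sec:blowup} treat the collapse and do not depend on the previous two, except in the final corollary.

\subsection*{Notation}
The constants $C,c>0$ are deterministic and may depend on $\delta$, while $K$ is a finite random constant. All may change from line to line, and $f\sim g$ means $cg\le f\le Cg$. We write $\|\cdot\|$ for the $L^2$ norm, $\langle f,g\rangle=\int f\bar g$, $(f,g)=\operatorname{Re}\langle f,g\rangle$ and $\|f\|_{L^q_N}=\|\w^Nf\|_{L^q}$, where $\w=(1+|x|^2)^{1/2}$. Squares are denoted by $\Box(x,L)=x+(-L,L)^2$. We fix a smooth radial cutoff $\chi_0$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Finally,
\[
\eta(\ell)=\ell\,|\log\ell|^{1/2}.
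\]

\section{Definitions and Basics}\label{sec:basics}
\subsection{The ground state}
Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$ in $H^1(\RR^2)$. Set
\[
E_0(v)=\tfrac12\|\nabla v\|^2-\tfrac14\int|v|^4,\qquad \Lambda=1+y\cdot\nabla,\qquad \|\eps\|_*^2=\|\nabla\eps\|^2+\int|\eps|^2e^{-|y|}.
\]
The Poincar\'e and Sobolev inequalities give $\int|\eps|^qe^{-\gamma|y|}\le C_{q,\gamma}\|\eps\|_*^q$ for $q\ge2$ and $\gamma>0$. We use the following known facts.

\begin{lemma}\label{lem:Q}
\begin{enumerate}[(i)]
\item \cite{Wei83} $Q$ and its derivatives are $O(e^{-|y|})$, and $Q'/Q\to-1$ at infinity. We have $E_0(Q)=0$, $\|\nabla Q\|^2=M_*$, and $\int|v|^4\le2M_*^{-1}\|v\|^2\|\nabla v\|^2$ on $H^1$.
\item \cite{Wei85,Kwo89} $L^0_+=-\Delta+1-3Q^2$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1Q,\partial_2Q$. The operator $L^0_-=-\Delta+1-Q^2$ is nonnegative, and its kernel is spanned by $Q$.
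\item \cite{MR05,Rap05} For every $\kappa>0$ there is $\alpha>0$ with the following property. If $0\ne v\in H^1$, $\|v\|^2\le M_*+\alpha$ and $E_0(v)\le\alpha\|\nabla v\|^2$, then $\|e^{i\gamma}\lambda v(\lambda\cdot+x_0)-Q\|_{H^1}\le\kappa$ for some $\gamma,\lambda,x_0$.
\item (Spectral property \cite{FMR06}, see also \cite{YRZ18}.) Let $\eps=\eps_1+i\eps_2\in H^1$ with $\eps_1\perp Q,\Lambda Q,y_kQ$ and $\eps_2\perp\Lambda Q,\Lambda^2Q,\partial_kQ$ for $k=1,2$. Then
\[
\mathcal B(\eps):=\int|\nabla\eps|^2+Q\,(y\cdot\nabla Q)(3\eps_1^2+\eps_2^2)\ge c\|\eps\|_*^2 .
\]
\end{enumerate}
\end{lemma}

\subsection{Growth of the noise}
Let $G$ be radial, smooth away from $0$, supported in the unit ball and equal to $\frac1{2\pi}\log|x|$ near $0$. For $0<\ell\le1$ put $Y_\ell=G(\cdot/\ell)*\xi$. Then $\xi-\Delta Y_\ell=\varphi_\ell*\xi$, where $\varphi_\ell=\ell^{-2}\varphi(\cdot/\ell)$ and $\varphi\in C_c^\infty$. Let $\xi^\epsilon$ be a mollification of $\xi$ and
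\[
c_\epsilon=\mathbb E|\nabla G*\xi^\epsilon|^2=\tfrac1{2\pi}|\log\epsilon|+\text{const}+o(1).
\]
By \cite{HL15}, $|\nabla G*\xi^\epsilon|^2-c_\epsilon$ converges to a Wick square ${:}|\nabla Y_1|^2{:}$ in the H\"older space $\cC^{-1/2}_{loc}$, with all moments.

A \emph{gauge} is a real function $X$ such that $X-Y_1$ is smooth. We define $Z(X)$ by
\begin{equation}\label{Z}
Z(Y_1)=\varphi*\xi-{:}|\nabla Y_1|^2{:},\qquad Z(X+g)=Z(X)-\Delta g-2\nabla X\cdot\nabla g-|\nabla g|^2 .
\end{equation}
For $u=e^Xv$ and $u'=e^Xv'$, with $v,v'\in H^1$ of compact support, the form of $H$ is
\begin{equation}\label{form}
\h(u,u')=\int e^{2X}\nabla v\cdot\nabla\bar v'+\int Z(X)e^{2X}v\bar v',\qquad \h(u)=\h(u,u).
\end{equation}
The last integral is the duality between $\cC^{-1/2}$ and $B^{1/2}_{1,1}$. This is the limit of the form of $-\Delta+\xi^\epsilon+c_\epsilon$ when the gauge is mollified too, and it does not depend on $X$. For real Lipschitz $\chi$ we have
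\begin{align}
\h(\chi u,u')-\h(u,\chi u')&=\int e^{2X}\nabla\chi\cdot(v\nabla\bar v'-\bar v'\nabla v),\label{comm}\\
\h(\chi u)&=\operatorname{Re}\h(u,\chi^2u)+\|u\nabla\chi\|^2.\label{ims}
\end{align}

Let $\theta(x,\ell)$ be the least $\theta$ such that, in the variable $y=(x'-x)/\ell$ and on $|y|\le4$,
\begin{gather*}
\|\ell^2\xi\|_{\cC^{-5/4}}+\|Y_\ell\|_{\cC^{3/4}}+\|\ell^2\varphi_\ell*\xi\|_{L^\infty}+\|Y_\ell-Y_{\ell/2}\|_{C^3}\le\theta,\\
\|\ell^2(Z(Y_\ell)-\varphi_\ell*\xi)\|_{\cC^{-1/2}}\le\theta^2.
\end{gather*}
It depends only on the noise in $B(x,6\ell)$. The field $\tilde\xi=\ell\xi(x+\ell\,\cdot)$ is again a white noise, and in the variable $y$ we have $Y_\ell=\ell\,G*\tilde\xi$ and
\[
\ell^2(Z(Y_\ell)-\varphi_\ell*\xi)=\ell^2\big(\tfrac1{2\pi}|\log\ell|-{:}|\nabla G*\tilde\xi|^2{:}\big).
\]
The tail bounds for the first two Wiener chaoses therefore give
\begin{equation}\label{tail}
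\PP\big(\theta(x,\ell)>C\eta(\ell)+t\ell\big)\le Ce^{-ct^2},\qquad t\ge0.
\end{equation}
Suppose that $\theta(x,\ell)\le\theta\le1$ at all $x\in\ell\ZZ^2$ within distance $2\ell$ of the support of $v\bar v'$. A partition of unity at scale $\ell$ and the product rule $H^1\cdot H^1\subset B^{1/2}_{1,1}$ give
\begin{equation}\label{loc}
\Big|\int Z(Y_\ell)e^{2Y_\ell}v\bar v'\Big|\le C\theta\,(\|\nabla v\|+\ell^{-1}\|v\|)(\|\nabla v'\|+\ell^{-1}\|v'\|).
\end{equation}

Fix a small $\theta_0>0$. For large $B$, call a square $\Box$ \emph{$B$-tame} if $\theta(x,B^{-1/2})\le\theta_0$ at all $x\in B^{-1/2}\ZZ^2$ within distance $1$ of $\Box$. Put $\cH(\Box)=e^{Y_1}H^1_0(\Box)$.

\begin{lemma}\label{lem:tame}
For $L\ge1$, the square $\Box(x,L)$ fails to be $B$-tame with probability at most $CL^2e^{-cB}$. On a $B$-tame square, $Y=Y_{B^{-1/2}}$ satisfies $|Y|\le1$ and
\begin{equation}\label{tame}
\h(u)+B\|u\|^2\ge\tfrac12\|\nabla(e^{-Y}u)\|^2,\qquad u\in\cH(\Box).
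\end{equation}
Almost surely, for all $\Box$ and all $u\in\cH(\Box)$,
\begin{equation}\label{log}
c\|u\|_{L^6}^2\le\h(u)+\int(K+C_0\log\w)|u|^2.
\end{equation}
\end{lemma}
\begin{proof}
The first claims follow from \eqref{tail} and \eqref{loc}. For $C$ large, the probability that some $\Box(x,1)$ with $x\in\ZZ^2$ is not $(k+C\log\w)$-tame tends to $0$ as $k\to\infty$. So almost surely all of them are tame for some $k$. Take a partition $\sum\chi_x^2=1$ subordinate to these squares. By \eqref{ims}, $\sum\h(\chi_xu)\le\h(u)+C\|u\|^2$, and we also have $\|u\|_{L^6}^2\le\sum\|\chi_xu\|_{L^6}^2$. Now apply \eqref{tame} and the Sobolev inequality to each $\chi_xu$.
\end{proof}

We also need gauges which are small on the whole plane. Set
\[
[v]_\ell^2=\|\nabla v\|^2+\ell^{-2}\|v\|^2+\int\w^\delta|v|^2 .
\]

\begin{lemma}\label{lem:gauge}
Almost surely there are $\ell_*>0$ and gauges $X_\ell$, $0<\ell\le\ell_*$, depending smoothly on $\ell$, such that
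\begin{gather}
\|X_\ell\|_{L^\infty}+\|\ell\partial_\ell X_\ell\|_{L^\infty}\le C\eta(\ell),\qquad\|\nabla(X_\ell-X_{\ell_*})\|_{L^\infty}\le C|\log\ell|^{3/2},\label{g1}\\
\Big|\int Z(X_\ell)e^{2X_\ell}v\bar v'\Big|\le C\eta(\ell)[v]_\ell[v']_\ell.\label{g2}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{tail} and Borel--Cantelli there is a random $k_*$ such that
\[
\theta(x,2^{-k})\le C2^{-k}(k+\log\w)^{1/2}\qquad\text{for all }k\ge k_*,\ x\in2^{-k}\ZZ^2 .
\]
Take $\ell_*\le2^{-k_*-1}$ and $r_k=4^{k/\delta}$. Let $\vartheta$ be smooth, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Define
\[
X_\ell=\sum_{k\ge0}\vartheta(2^k\ell)\,g_k,\qquad g_k=\chi_0(\cdot/r_k)\,(Y_{2^{-k}}-Y_{2^{-k-1}}).
\]
On the support of $g_k$ we have $\log\w\le Ck$. Hence $g_k$ is $O(2^{-k}\sqrt k)$ in $C^3$ at scale $2^{-k}$, which proves \eqref{g1}.

Given $x$, let $m$ be the least integer with $2^m\ell\ge1$ and $r_m\ge|x|+1$. On $B(x,1)$ the sum telescopes to $Y_{2^{-m}}+\vartheta(2^{m-1}\ell)g_{m-1}$. By \eqref{Z}, the estimate \eqref{loc} holds there for $X_\ell$, at scale $2^{-m}$ and with $\theta=C\eta(2^{-m})\le C\eta(\ell)$. Minimality of $m$ gives $2^m\le C(\ell^{-1}+\w^{\delta/2})$. Summing over a unit partition gives \eqref{g2}.
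\end{proof}

\subsection{Set-up and conserved quantities}
Decrease $\ell_*$ so that the constants $C\eta(\ell_*)$ above are small, and put $X=X_{\ell_*}$. Define
\[
D(u)=\|\nabla(e^{-X}u)\|,\qquad V(u)=\int\w^\delta|u|^2,\qquad\|u\|_\cE^2=D(u)^2+V(u).
\]
The energy space $\cE$ consists of the functions for which this norm is finite. It embeds compactly in $L^q$ for $2\le q<\infty$, with $\|u\|_{L^q}\le C\sqrt q\|u\|_\cE$. By \eqref{g2}, the form $\h$ and the inequality \eqref{log} extend to $\cE$, and
\begin{equation}\label{equiv}
\tfrac12D^2-V-KM\le\h\le2D^2+V+KM,\qquad M(u)=\|u\|^2.
\end{equation}
The energy is $E(u)=\frac12\h(u)-\frac14\int|u|^4$.

Following \cite{MZ26}, a \emph{solution} of \eqref{nls} is a function $u\in L^\infty_{loc}(I;\cE)\cap W^{1,\infty}_{loc}(I;\cE')$ such that
\[
i\langle\partial_tu,u'\rangle=\h(u,u')-\langle|u|^2u,u'\rangle\qquad\text{for all }u'\in\cE .
\]
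Testing with $\chi u$ and using \eqref{comm} gives the flux identity
\begin{equation}\label{flux}
\frac{\dd}{\dd t}\int\chi|u|^2=2\int\nabla\chi\cdot J(u),\qquad J(u)=e^{2X}\operatorname{Im}(\bar v\nabla v),\qquad \|J(u)\|_{L^1}\le C\|u\|D(u).
\end{equation}
By truncation it holds for every Lipschitz $\chi$ with $|\chi|\le C\w^\delta$. In particular $M$ is conserved and $|\frac{\dd}{\dd t}V|\le C\|u\|D$.

\section{Local existence}\label{sec:local}
We need a local theory for the focusing sign with the correct scaling. It follows from the fact that mass needs time to concentrate.

\begin{proposition}\label{prop:local}
Every $u_0\in\cE$ has a unique maximal solution. It is continuous in $\cE$ and conserves $E$. With $N=\|u(t_0)\|_\cE+K$, it exists and satisfies $\|u(t)\|_\cE\le CN$ for $|t-t_0|\le cN^{-2}$. Here $C,c$ depend on an upper bound for the mass. If $M(u_0)<M_*$, the solution is global.
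\end{proposition}
\begin{proof}
Let $t_0=0$. Restrict $\h$ to $\cH(\Box(0,n))$, where it is closed and bounded below. Replace the nonlinearity by $\min(|u|^2,n)u$ and the datum by $\chi_0(4x/n)u_0$. This problem has a global solution in the form domain, which conserves its mass and energy \cite[Theorem 3.3.1]{Caz03} and satisfies \eqref{flux}.

Suppose that its norm in $\cE$ is at most $AN$ for $|t|\le\tau=\kappa^2/(AN^2)$, and put $r=\kappa/N$. Initially each ball of radius $2r$ has mass at most $Cr\|u_0\|_{L^4}^2\le C\kappa$. By \eqref{flux}, for $|t|\le\tau$ each ball of radius $r$ has mass at most $C\kappa$, and $V\le CN^2$. The Gagliardo--Nirenberg inequality on balls of radius $r$ gives $\int|u|^4\le C\kappa(D^2+r^{-2})$. If $\kappa$ is small, conservation of energy and \eqref{equiv} yield $\|u\|_\cE^2\le CN^2/\kappa$. The bootstrap closes with $A^2=4C/\kappa$.

A subsequence converges in $C([-\tau,\tau];L^2\cap L^6)$ to a solution. By \eqref{log}, $\h+\epsilon V+K_\epsilon M\ge0$ for every $\epsilon>0$. Hence $\h$ is weakly lower semicontinuous on bounded sets of $\cE$, and $E(u(t))\le E(u_0)$.

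For uniqueness we argue as in \cite{Oga90}. For two solutions and $q\ge2$, the function $f=\|u_1-u_2\|^2$ satisfies
\[
|f'|\le C\big\||u_1|+|u_2|\big\|_{L^{2q+2}}^{2+2/q}f^{1-1/q}\le C'qf^{1-1/q}.
\]
If $f(0)=0$, then $f\le(C'|t|)^q$ for all $q$, so $f$ vanishes for small $|t|$. Uniqueness and time reversal turn the energy inequality into an equality. Thus $u$ is weakly continuous and its equivalent norm $(\h+2V+KM)^{1/2}$ is continuous, so $u\in C(I;\cE)$.

Finally, let $M<M_*$ and $v=e^{-X_\ell}u$. Lemmas \ref{lem:Q}(i) and \ref{lem:gauge} give
\[
2E\ge(1-M/M_*-C\eta(\ell))\|\nabla v\|^2-C(V+\ell^{-2}).
\]
For a fixed small $\ell$ this shows $D^2\le C'(1+V)$. Since $|V'|\le CD$, the solution is global.
\end{proof}

\section{The resolvent at negative energies}\label{sec:resolvent}
In this section $\omega$ is fixed and large. Although $H+\omega$ is not invertible on $L^2$, we show that it can be inverted on decaying functions.

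For $\Box=\Box(x,L)$ let $H_\Box$ be the operator associated with $\h$ on $\cH(\Box)$, and let $\cG_\Box=(H_\Box+\omega)^{-1}$. We call $\Box$ \emph{regular} if it is $L$-tame and $\|\cG_\Box\|\le L^{10}$. On a regular square with $L\ge\omega$ we use the norm $\|u\|_\Box^2=\h(u)+2L\|u\|^2$. By \eqref{tame} it controls $\|u\|_{L^6}$. By the spectral theorem, $\cG_\Box$ maps its dual norm to it with bound $CL^{11}$. The next lemma is a Wegner estimate \cite{Weg81}.

\begin{lemma}\label{lem:wegner}
For $L\ge\omega$, the square $\Box(x,L)$ is regular with probability at least $1-CL^{-6}$.
\end{lemma}
\begin{proof}
Let $\gamma$ be the average of $\xi$ over $\Box^+=\Box(x,L+3)$. It is Gaussian, has density at most $CL$, and is independent of $\xi'=\xi-\gamma1_{\Box^+}$. The $j$-th eigenvalue $E_j$ of $H_\Box$ is, by min-max, the limit of the $j$-th Dirichlet eigenvalue of $-\Delta+\xi^\epsilon+c_\epsilon$. So $E_j-\gamma$ is a function of $\xi'$, and $\PP(|E_j+\omega|\le L^{-10})\le CL^{-9}$. If $\Box$ is $L$-tame, \eqref{tame} shows that at most $CL^3$ eigenvalues are negative. A union bound concludes.
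\end{proof}

Set $L_0=\omega^{20}$ and $L_{j+1}=L_j^{3/2}$. A square $\Box(x,L_0)$ is \emph{good} if it is $\omega/2$-tame. A square $\Box=\Box(x,L_{j+1})$ is good if it is regular and the following holds. Among the squares $\Box(y,L_j)\subset\Box$ with $y\in x+\frac{L_j}{10}\ZZ^2$, any two which are not good have centres within distance $3L_j$ in the sup norm.

Goodness depends only on the noise within distance $3$ of the square. So the largest probability $p_j$ of not being good at scale $L_j$ satisfies $p_{j+1}\le CL_j^2p_j^2+CL_{j+1}^{-6}$. Lemma \ref{lem:tame} and induction give
\begin{equation}\label{pj}
p_j\le L_j^{-5}.
\end{equation}
We write $\frac1{10}\Box$ for the concentric square ten times smaller.

\begin{lemma}\label{lem:good}
Let $\Box=\Box(x,L)$ be good, with $L=L_j$ and $j\ge1$. There is a cutoff $\chi\in C_c^\infty(\Box)$, equal to $1$ on $\frac1{10}\Box$, with the following property. Let $\psi\in e^{Y_1}H^1(\Box)$ solve $(H+\omega)\psi=f$ in $\Box$, with $f\in L^2$ supported in $\frac1{10}\Box$. Let $\Box'\supset\Box$ be a regular square of half-side at most $L^2$. Then
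\begin{equation}\label{step}
\|\chi\psi-\cG_{\Box'}f\|_{\Box'}\le e^{-L^{1/4}}\|\psi\|_{L^2(\Box)}.
\end{equation}
\end{lemma}
\begin{proof}
We prove at the same time that on any good square every solution with $f=0$ satisfies
\begin{equation}\label{contract}
\|\psi\|_{L^2(\frac1{10}\Box)}\le\tfrac1{50}\|\psi\|_{L^2(\Box)}.
\end{equation}
For $j=0$, \eqref{ims} and \eqref{tame} give $\frac\omega2\|\chi\psi\|^2\le\|\psi\nabla\chi\|^2$ for any cutoff $\chi$, which implies \eqref{contract}. For $j\ge1$, \eqref{contract} follows from \eqref{step} with $\Box'=\Box$. It remains to deduce \eqref{step} from \eqref{contract} at the scale $l=L_{j-1}$.

One of the annuli $0.2L\le|x'-x|_\infty\le0.4L$ and $0.6L\le|x'-x|_\infty\le0.8L$ meets only good subsquares. Put $m(y)=\|\psi\|_{L^2(\Box(y,l/10))}$. For a subsquare $\Box(y,l)$ in this annulus, \eqref{contract} gives $m(y)\le\frac{21}{50}\max m(y')$, the maximum being over the $21^2$ grid points with $|y'-y|_\infty\le l$. In the middle half of the annulus we can iterate this $cL/l=cL^{1/3}$ times. So the $L^2$ norm of $\psi$ there is at most $CL\,2^{-cL^{1/3}}\|\psi\|_{L^2(\Box)}$.

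Let $\chi$ pass from $1$ to $0$ in the middle quarter of the annulus. Let $\tilde\chi$ be supported in the middle half and equal to $1$ on the middle quarter. By \eqref{ims}, $\h(\tilde\chi\psi)\le\|\psi\nabla\tilde\chi\|^2$. By \eqref{comm} and \eqref{tame}, for $g\in\cH(\Box')$,
\[
|\h(\chi\psi,g)+\omega\langle\chi\psi,g\rangle-\langle f,g\rangle|\le C\|\tilde\chi\psi\|_{\Box'}\|g\|_{\Box'}\le CL^22^{-cL^{1/3}}\|\psi\|_{L^2(\Box)}\|g\|_{\Box'}.
\]
Applying $\cG_{\Box'}$ costs at most $CL^{22}$, and \eqref{step} follows.
\end{proof}

Put $\Box_j=\Box(0,L_j)$ and $\cG_jf=\cG_{\Box_j}(1_{\Box_j}f)$, extended by zero. Note that $L_1=\omega^{30}$.

\begin{proposition}\label{prop:K}
With probability at least $1-\omega^{-3}$, the square $\Box_1$ is $\omega/2$-tame and there is a real linear map $\cK:L^2_{90}\to\cE$ with $(H+\omega)\cK f=f$. It maps $L^2_{3N}$ to $L^6_{3N/2}$ for every $N\ge30$, and
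\begin{equation}\label{K}
\|\cG_1f\|_{L^6_{30}}\le C\|f\|_{L^2_{30}},\qquad\|(\cK-\cG_1)f\|_{L^6_{30}}\le\omega^{-30}\|f\|_{L^2_{90}}.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{pj} and Lemma \ref{lem:tame} we may assume that all $\Box_j$ with $j\ge1$ are good and that $\Box_1$ is $\omega/2$-tame. The first bound in \eqref{K} follows from \eqref{ims} with $\chi=\w^{30}$ and from \eqref{tame}, since $|\nabla\chi|\le30\chi$ and $\omega$ is large.

If $f$ is supported in $\frac1{10}\Box_j$, apply \eqref{step} to $\psi=\cG_jf$, first with $\Box'=\Box_j$ and then with $\Box'=\Box_{j+1}$. This gives
\[
\|(\cG_{j+1}-\cG_j)f\|_{\Box_{j+1}}\le L_j^{12}e^{-L_j^{1/4}}\|f\|.
\]
For general $f$, let $f_1$ be its restriction to $\frac1{10}\Box_1$ and $f_k$ its restriction to $\frac1{10}\Box_k\setminus\frac1{10}\Box_{k-1}$. Define
\[
\cK f=\sum_{k\ge1}\Big(\cG_kf_k+\sum_{j\ge k}(\cG_{j+1}-\cG_j)f_k\Big).
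\]
On $\cH(\Box_j)$ we have $\|g\|_\cE\le K\|g\|_{\Box_j}$ and $\|g\|_{L^6_{3N/2}}\le C_NL_j^{3N/2}\|g\|_{\Box_j}$. For $k\ge2$ and $N\ge30$,
\[
\|\cG_kf_k\|_{L^6_{3N/2}}\le C_NL_k^{3N/2+11}L_{k-1}^{-3N}\|f\|_{L^2_{3N}}\le C_NL_{k-1}^{-6}\|f\|_{L^2_{3N}}.
\]
The term $\cG_1(f-f_1)$ obeys the same bound with $L_1^{-6}$. So the series converges in $\cE$ and in $L^6_{3N/2}$, and \eqref{K} holds. Since $\cK f_k=\lim_j\cG_jf_k$, testing against compactly supported functions gives $(H+\omega)\cK f=f$.
\end{proof}

\section{Solitary waves and their stability}\label{sec:waves}
Fix a ball $O\subset\RR^2$ and a sign $\pm$. In the proofs of this section the constants may depend on $O$, and $o(1)$ refers to $\omega\to\infty$. Let $\cX$ be the space of real functions in $L^6_{30}$. We first build an approximate wave in a deep well of the noise.

\begin{lemma}\label{lem:approx}
There is a universal $a>0$ such that the following holds for large $\omega$, with probability at least $1-C\omega^{-3}$. There are $x_\omega\in O$ and a real $\phi_0\in\cH(\Box_1)$, supported in $B(x_\omega,3)$, such that:
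\begin{enumerate}[(i)]
\item $\|\phi_0-\sqrt\omega Q(\sqrt\omega(\cdot-x_\omega))\|=o(1)$, $\|\phi_0\|_\cX\le C\omega^{1/3}$ and $\|\phi_0-\cG_1\phi_0^3\|_\cX\le e^{-c\sqrt\omega}$.
\item $M(\phi_0)=M_*\pm(a+o(1))\sqrt{\log\omega/\omega}$ and
\[
\tfrac14\int\phi_0^4-\tfrac\omega2M(\phi_0)=-(1\pm\tfrac12)(a+o(1))\sqrt{\omega\log\omega}.
\]
\item $H_{\Box_1}+\omega-3\phi_0^2$ has an inverse of norm at most $C$ from $L^2$ to $L^6$.
\item For $r=r_1+ir_2\in\cH(\Box_1)$,
\[
\h(r)+\omega\|r\|^2-\int\phi_0^2(3r_1^2+r_2^2)\ge\omega^{-1/2}(\h(r)+\omega\|r\|^2)-\omega^2|\langle r,\phi_0\rangle|^2 .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: a model problem.} Let $\ell=\omega^{-1/2}$ and $\eta=\eta(\ell)$. By \eqref{tail} we may assume that $\theta(x,\ell)\le C\eta$ on $\ell\ZZ^2\cap B(0,5L_1)$, and also that $\Box_1$ is $\omega/2$-tame. Multiply $Y_\ell$ and $Z(Y_\ell)$ by $\zeta=\chi_0(\cdot/2L_1)$ and insert the results $\hat Y,\hat Z$ in \eqref{form}. This defines a form $\hat\h$ on $e^{\hat Y}H^1$, which satisfies \eqref{ims} and agrees with $\h$ on $\cH(\Box_1)$.

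Fix $x_0\in O$. Until Step 5 we work in the variable $y=(x-x_0)/\ell$. Functions are rescaled so as to keep their mass, and forms are multiplied by $\ell^2$. For real $u=e^{\hat Y}v$ and $\nu$ near $1$ put
\[
S_\nu(v)=\tfrac12\hat\h(u)+\tfrac\nu2\|u\|^2-\tfrac14\int u^4=E_0(v)+\tfrac\nu2\|v\|^2+P_\nu(v).
\]
The polynomial $P_\nu$ has coefficients of norm $O(\eta)$ on $H^1$. Up to coefficients of norm $O(\eta^2)$ it equals
\[
\int\zeta Y_\ell\,(|\nabla v|^2+\nu v^2-v^4)+\frac12\int\zeta\,(\ell\tilde\xi-\Delta Y_\ell)\,v^2,\qquad\tilde\xi=\ell\xi(x_0+\ell\,\cdot).
\]
For $v=Q_{z,\nu}:=\sqrt\nu Q(\sqrt\nu(\cdot-z))$ we have $|\nabla v|^2+\nu v^2-v^4=\frac12\Delta v^2$, so the terms in $Y_\ell$ cancel. Since $Q$ decays exponentially,
\begin{equation}\label{P}
P_\nu(Q_{z,\nu})=\tfrac\ell2\mathcal V(z,\nu)+O(\eta^2),\qquad\mathcal V(z,\nu)=\langle\tilde\xi,\chi_0(\ell^{1/2}\cdot)Q_{z,\nu}^2\rangle,
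\end{equation}
in $C^2$ near $(z,\nu)=(0,1)$. All derivatives of $\mathcal V$ are $O(\sqrt{\log\omega})$ there.

\emph{Step 2: choice of $x_0$.} At $(z,\nu)=(0,1)$ the radial functions $Q^2$, $\partial_\nu Q_{z,\nu}^2$, $\partial_\nu^2Q_{z,\nu}^2$ and $\Delta Q^2$ are linearly independent. Indeed, their ratios to $Q^2$ behave at infinity like $1$, $-|y|$, $|y|^2$ and $4$, and $\Delta Q^2$ has integral zero. So there is a radial $w\in L^2$ such that $\mathcal W(z,\nu)=\langle w,Q_{z,\nu}^2\rangle$ satisfies at $(0,1)$
\[
\mathcal W=-2,\quad\partial_\nu\mathcal W=\pm1,\quad\partial_\nu^2\mathcal W=1,\quad\nabla_z^2\mathcal W=\mathrm{Id},\quad\nabla_z\mathcal W=\partial_\nu\nabla_z\mathcal W=0.
\]
Let $A=a\sqrt{\log\omega}$ with $a^2\|w\|^2=\frac12$. With probability at least $\frac12$, the derivatives of $\mathcal V$ of order at most two at $(0,1)$ are bounded by a fixed $C$. This event is symmetric, so by the Cameron--Martin formula its translate by $Aw$ has probability at least $\frac12e^{-A^2\|w\|^2/2}=\frac12\omega^{-1/4}$.

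The function $\mathcal V$ depends only on the noise in $B(x_0,2\ell^{1/2})$, and $O$ contains $c\sqrt\omega$ disjoint such balls. Outside an event of probability $e^{-c\omega^{1/4}}$, we can therefore choose $x_0$ so that the derivatives of $\mathcal V-A\mathcal W$ of order at most two are $O(1)$ at $(0,1)$. Note that $\ell A\sim\eta$ and $\eta^2=o(\ell)$.

\emph{Step 3: reduction.} Let $\mathcal N$ be the $L^2$-orthogonal complement of $\partial_1Q_{z,\nu},\partial_2Q_{z,\nu}$ in $H^1$. By Lemma \ref{lem:Q}(ii) and the implicit function theorem there is $v(z,\nu)\in Q_{z,\nu}+\mathcal N$ at which $S_\nu'$ vanishes on $\mathcal N$. It satisfies $v(z,\nu)-Q_{z,\nu}=O(\eta)$ in $C^2$ with values in $H^1$. As $Q_{z,\nu}$ is a critical point of the unperturbed functional, \eqref{P} gives
\[
g(z,\nu):=S_\nu(v(z,\nu))=\tfrac\nu2M_*+\tfrac\ell2\mathcal V(z,\nu)+O(\eta^2)\quad\text{in }C^2 .
\]
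By Step 2, $g(\cdot,1)$ has a nondegenerate local minimum at a point $z_0=O(1/A)$. At $(z_0,1)$, the derivatives of $g-\frac\nu2M_*$ of order at most two are $\frac12\ell A$ times those of $\mathcal W$ at $(0,1)$, up to $o(\ell A)$. This minimum continues to a curve $z(\nu)$ with $z'(1)=o(1)$.

Since $\partial_zv=-\nabla Q_{z,\nu}+O(\eta)$ is transversal to $\mathcal N$, the function $v(z(\nu),\nu)$ is a critical point of $S_\nu$. Put $\phi_\nu=e^{\hat Y}v(z(\nu),\nu)$, $\hat\phi=\phi_1$ and $d(\nu)=g(z(\nu),\nu)$. Then $d'(\nu)=\frac12\|\phi_\nu\|^2$, and
\begin{equation}\label{d}
\begin{gathered}
\|\hat\phi\|^2=M_*+\ell A(\pm1+o(1)),\qquad d''(1)=\tfrac12\ell A(1+o(1)),\\
\tfrac14\int\hat\phi^4-\tfrac12\|\hat\phi\|^2=d(1)-d'(1)=-\ell A(1\pm\tfrac12+o(1)).
\end{gathered}
\end{equation}

\emph{Step 4: coercivity.} Let $L_+$ and $L_-$ be the operators of the forms $\hat\h+1-3\hat\phi^2$ and $\hat\h+1-\hat\phi^2$. The first form is the Hessian of $S_1$. On $\mathcal N$ it is a small perturbation of $L^0_+$, so it has one negative direction and is uniformly positive on a complement. The vectors $\partial_{z_k}v$ are orthogonal to $\mathcal N$ for this Hessian, which equals $\nabla_z^2g\ge c\eta$ on them. Hence $L_+\ge c\eta(\hat\h+1)$ on a subspace of codimension one, while $(L_+\hat\phi,\hat\phi)=-2\int\hat\phi^4\le-c$.

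Differentiating the equation in $\nu$ gives $L_+^{-1}\hat\phi=-\partial_\nu\phi_\nu$, which is $O(1)$ in $L^2$. For $\tau=c'\eta$ with $c'$ small, the resolvent identity yields
\[
((L_+-\tau)^{-1}\hat\phi,\hat\phi)\le-d''(1)+C\tau<0 .
\]
So $L_+-\tau$, which has one negative direction, is negative on $(L_+-\tau)^{-1}\hat\phi$. It is therefore nonnegative on the orthogonal complement of this vector for its own form, which is $\hat\phi^\perp$. Next, $L_-\hat\phi=0$, and Lemma \ref{lem:Q}(ii) gives $L_-\ge c$ on $\hat\phi^\perp$. Splitting off the component along $\hat\phi$ and using $L_+\hat\phi=-2\hat\phi^3$, we obtain
\[
(L_+r_1,r_1)+(L_-r_2,r_2)\ge c\eta\|r\|^2-C\eta^{-1}|\langle r,\hat\phi\rangle|^2 .
\]
The left side is also at least $\frac12(\hat\h(r)+\|r\|^2)-C\|r\|^2$. A convex combination allows us to replace $\|r\|^2$ on the right by $\hat\h(r)+\|r\|^2$.

\emph{Step 5: truncation.} Use \eqref{ims} with $\chi=e^{\min(|y|,n)/2}$:
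\[
\hat\h(\chi\hat\phi)+\tfrac34\|\chi\hat\phi\|^2\le\int\chi^2\hat\phi^4\le2\int\chi^2Q^2\hat\phi^2+2\|\hat\phi-Q\|_{L^4}^2\|\chi\hat\phi\|_{L^4}^2 .
\]
The first term on the right is bounded and the second can be absorbed. So $e^{|y|/2}\hat\phi$ is bounded in the form norm. Return to the variable $x$ and set $x_\omega=x_0$ and $\phi_0=\chi_0(\cdot-x_0)\hat\phi$. Then $\phi_0-\hat\phi=O(e^{-c\sqrt\omega})$ in the form norm, which gives (i). Statement (ii) follows from \eqref{d}, and (iv) from Step 4, because $\eta\sqrt\omega\to\infty$.

On $\cH(\Box_1)$, the form $\h+\omega-3\phi_0^2$ is at most $-c(\h+\omega)$ at $\phi_0$, and at least $c\eta(\h+\omega)$ on a subspace of codimension one. By min-max its inverse is $O(1/\eta)$ from the dual of the form norm to the form norm. By \eqref{tame}, the form norm controls $\|r\|_{L^6}+\sqrt\omega\|r\|$. This proves (iii).
\end{proof}

Far from the origin there are wells of depth larger than $\omega$. To compensate for them, let $C_0$ be as in \eqref{log} and put
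\[
R=e^{\omega/(4C_0)},\qquad W(x)=\frac{2C_0}{\delta}\Big(\frac{|x|^\delta}{R^\delta}-1\Big)_+,\qquad|r|_\omega^2=\h(r)+\int(\omega+W)|r|^2 .
\]
For $\omega\ge K$ large enough, the weight in \eqref{log} is at most $\frac12(\omega+W)$. Together with \eqref{equiv}, this gives
\begin{equation}\label{norms}
\|r\|_{L^6}+\sqrt\omega\|r\|+R^{-1/2}\|r\|_\cE\le C|r|_\omega,\qquad|r|_\omega\le C\sqrt\omega\|r\|_\cE .
\end{equation}
For functions supported in $|x|\le R$, the norm $|r|_\omega$ is the natural energy norm at frequency $\omega$.

\begin{theorem}\label{thm:waves}
Almost surely, for all $\omega>0$ outside a set of finite Lebesgue measure, there is a real $\phi\in\cE$ with the following properties.
\begin{enumerate}[(i)]
\item $e^{i\omega t}\phi$ solves \eqref{nls}, and $\phi\in L^6_N$ for every $N$. Moreover $\|\phi-\sqrt\omega Q(\sqrt\omega(\cdot-x_\omega))\|=o(1)$ for some $x_\omega\in O$.
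\item $D(\phi)\sim\sqrt\omega$, $V(\phi)=O(1)$, and
\[
M(\phi)=M_*\pm(a+o(1))\sqrt{\log\omega/\omega},\qquad E(\phi)=-(1\pm\tfrac12)(a+o(1))\sqrt{\omega\log\omega}.
\]
\item If $\|u_0-\phi\|_\cE\le\omega^{-5}$, the solution exists for $|t|\le e^{c\omega}$, and for these times
\[
\inf_\gamma|u(t)-e^{i\gamma}\phi|_\omega\le\omega^2\|u_0-\phi\|_\cE .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
For each large $\omega$, Proposition \ref{prop:K} and Lemma \ref{lem:approx} fail with probability $O(\omega^{-3})$. By Fubini's theorem, almost surely they fail only for a set of $\omega$ of finite measure. Fix $\omega\ge K$ outside this set.

\emph{Existence.} We solve $\phi=\cK\phi^3$ in $\cX$. With $\phi=\phi_0+r$ this reads
\begin{equation}\label{fix}
(1-3\cG_1\phi_0^2)r=(\cG_1\phi_0^3-\phi_0)+\cG_1(3\phi_0r^2+r^3)+(\cK-\cG_1)(\phi_0+r)^3.
\end{equation}
The equation $(1-3\cG_1\phi_0^2)r=g$ is solved by $r=g+r'$, where $(H_{\Box_1}+\omega-3\phi_0^2)r'=3\phi_0^2g$. Lemma \ref{lem:approx}(iii) gives $\|r'\|_{L^6}\le C\omega^{2/3}\|g\|_\cX$. Since $r'=3\cG_1(\phi_0^2r)$, \eqref{K} then gives $\|r'\|_\cX\le C\omega^{4/3}\|g\|_\cX$. So the inverse has norm at most $\omega^2$.

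Now $\|f^3\|_{L^2_{90}}=\|f\|_\cX^3$. By \eqref{K} and Lemma \ref{lem:approx}(i), the equation \eqref{fix} defines a contraction on the ball $\|r\|_\cX\le\omega^{-20}$. Its fixed point gives $\phi\in\cE$ with $H\phi+\omega\phi=\phi^3$. If $\phi\in L^6_N$ with $N\ge30$, then $\phi=\cK\phi^3\in L^6_{3N/2}$, and (i) follows. The equation gives $E(\phi)=\frac14\int\phi^4-\frac\omega2M(\phi)$ and $\h(\phi)=4E(\phi)+\omega M(\phi)$. Hence (ii) follows from Lemma \ref{lem:approx}(ii) and \eqref{equiv}.

\emph{Stability.} Take $\chi_1^2+\chi_2^2=1$ with $\chi_1$ supported in $\Box_1$, equal to $1$ on $\frac1{10}\Box_1$, and $|\nabla\chi_k|\le C/L_1$. Apply \eqref{ims}, and use Lemma \ref{lem:approx}(iv) for $\chi_1r$, noting that $W=0$ on $\Box_1$. Since $\|\phi-\phi_0\|_\cX\le\omega^{-20}$, we get for all $r\in\cE$
\begin{equation}\label{coer}
\mathcal Q(r):=|r|_\omega^2-\int\phi^2(3r_1^2+r_2^2)\ge\tfrac14\omega^{-1/2}|r|_\omega^2-2\omega^2|\langle r,\phi\rangle|^2 .
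\end{equation}

Let $\epsilon=|u_0-\phi|_\omega$. Write $u=e^{i\gamma}(\phi+r)$ with $\gamma=\arg\langle u,\phi\rangle$, so that $\langle r,\phi\rangle$ is real and $|r(0)|_\omega\le C\epsilon$. We argue as long as $|r|_\omega\le\omega^{-2}$. By the equation for $\phi$,
\[
\mathcal F:=(2E+\omega M)(u)-(2E+\omega M)(\phi)+\int W|r|^2=\mathcal Q(r)-\int\big(2\phi r_1|r|^2+\tfrac12|r|^4\big).
\]
The last integral is $O(|r|_\omega^3)$. Conservation of mass gives $|\langle r,\phi\rangle|\le C\omega^{-1/2}\epsilon+\|r\|^2$. Hence, by \eqref{coer},
\begin{equation}\label{F}
|r|_\omega^2\le C\omega^{1/2}(\mathcal F+C\omega\epsilon^2),\qquad\mathcal F(0)\le C\epsilon^2 .
\end{equation}

Only the term $\int W|r|^2$ in $\mathcal F$ depends on time. We have
\[
i\partial_tr=(H+\dot\gamma-|u|^2)r+(\dot\gamma-\omega+\phi^2-|u|^2)\phi .
\]
Since $\langle r,\phi\rangle$ stays real, pairing with $\phi$ gives
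\[
(\dot\gamma-\omega)\langle\phi+r,\phi\rangle=((|u|^2-\phi^2)(\phi+r),\phi),
\]
so $|\dot\gamma-\omega|\le C\omega|r|_\omega$. As in \eqref{flux},
\[
\mathcal F'=2\int\nabla W\cdot J(r)+2\operatorname{Im}\int(\dot\gamma-\omega+\phi^2-|u|^2)W\phi\,\bar r .
\]
Here $|\nabla W|\le C/R$. Also $W\le CR^{-2}\w^2$, so that $\|W\phi\|_{L^2\cap L^4}\le1/R$. With \eqref{norms} we obtain $|\mathcal F'|\le CR^{-1/2}|r|_\omega^2$. Gronwall's lemma and \eqref{F} show that for $|t|\le R^{1/4}$
\[
|r|_\omega\le C\omega^{3/4}\epsilon\le\omega^2\|u_0-\phi\|_\cE\le\omega^{-3}.
\]
This closes the bootstrap. By \eqref{norms} the solution stays bounded in $\cE$, so it exists for these times.
\end{proof}

\section{A virial inequality near the ground state}\label{sec:virial}
This section is deterministic. It gives a version of the local virial inequality of \cite{MR05,MR03}, in a form which can be applied to \eqref{nls}. We state it for a single function, without assumption on the momentum, and for functionals which are smooth on $L^2$. Put
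\[
E_0'(U)=-\Delta U-|U|^2U,\qquad\mathcal S_b(U)=E_0'(U)+U-ib\Lambda U .
\]

\begin{lemma}\label{lem:profile}
For small $|b|$ there are radial functions $R_b=P_be^{-ib|y|^2/4}$, with $P_b=P_{-b}$ real and $P_0=Q$, such that $b\mapsto e^{\langle y\rangle/2}R_b$ is $C^3$ with values in $H^{10}$. For some $c_1>0$, the error $\Psi_b=\mathcal S_b(R_b)$ satisfies
\[
\|e^{\langle y\rangle/2}\Psi_b\|_{H^2}\le C\Gamma(b),\qquad\Gamma(b):=e^{-c_1/|b|}.
\]
\end{lemma}
\begin{proof}
Take a radial $\Theta\in C_c^\infty$ with $0\le\Theta\le r_0^2$ and $\Theta(y)=|y|^2/4$ for $|y|\le r_0$. We solve
\[
-\Delta P+P-P^3=\Theta(by)P
\]
for radial $P\in e^{-\gamma\langle y\rangle}H^{10}$. By Lemma \ref{lem:Q}(ii) and the Fredholm alternative, $L_+^0$ has a bounded inverse on these spaces for $\frac12\le\gamma\le\frac34$. Multiplication by $\Theta(b\,\cdot)$ has norm at most $Cr_0^2+C_{r_0}|b|$, and $\Theta(b\,\cdot)Q=O(b^2)$. For small $r_0$ and $b$, the contraction principle gives $P_b=Q+O(b^2)$ with $\gamma=\frac34$. Each derivative of the equation in $b$ produces a factor $O(|y|)$, which is absorbed by decreasing $\gamma$ slightly. Finally
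\[
\Psi_b=\big(\Theta(by)-\tfrac14b^2|y|^2\big)R_b
\]
is supported in $|y|\ge r_0/|b|$.
\end{proof}

For $p=(\lambda,x_0,\gamma,\beta)$ define
\[
T_pU(x)=\lambda^{-1}e^{i\gamma+i\beta\cdot y}U(y),\qquad y=(x-x_0)/\lambda .
\]
These unitary maps form a group, whose generators $\mathcal A_j$ are $\Lambda,i,\partial_k,iy_k$. Let $\mathcal T$ be the set of points within a small fixed $L^2$ distance of the orbit of $Q$. Each $z\in\mathcal T$ has a unique decomposition $z=T_p(R_b+\eps)$ with $b$ and $\|\eps\|$ small and, writing $R=R_b$,
\begin{equation}\label{orth}
(\eps,\zeta)=0\qquad\text{for }\zeta=\Lambda R,\ y_kR,\ i\Lambda^2R,\ i\partial_kR,\ i\Lambda R .
\end{equation}
This follows from the implicit function theorem and the group invariance. Indeed, at $b=0$ the tangent directions are $\Lambda Q,\partial_kQ,iQ,iy_kQ$ and $\partial_bR=-i|y|^2Q/4$. Since $(Q,\Lambda Q)=0$, their pairings with the functions $\zeta$ form a triangular matrix with nonzero diagonal. We also use the corrected scale
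\[
\mu=\lambda\,I^{1/2}/\|yQ\|,\qquad I=\|yR\|^2+2(\eps,|y|^2R).
\]

The functionals $F\in\{b,\log\mu\}$ are $C^2$ and Lipschitz on $\mathcal T\subset L^2$. The $L^2$ gradient $F'(z)$ is the image under $T_p$ of a combination of the functions $\zeta$ and $|y|^2R$. Its coefficients are bounded and Lipschitz in $z$. Hence, if $z$ is close to $v\in\mathcal T$ and the parameters of $v$ satisfy $|\beta|\le1$ and $\lambda\le1$,
\begin{equation}\label{lip}
[F'(z)]_\lambda\le C(\lambda^{-1}+\langle x_0\rangle^{\delta/2}),\qquad\|\psi\|+\lambda\|\nabla\psi\|\le C\|z-v\|\quad\text{for }\psi=F'(z)-F'(v).
\end{equation}

\begin{lemma}\label{lem:virial}
Let $\alpha$ be small and let $0\ne v\in H^1$ satisfy $\|v\|^2\le M_*+\alpha$ and $E_0(v)\le\alpha\|\nabla v\|^2$. Then $v\in\mathcal T$, $\lambda\|\nabla v\|\sim1$, and $|b|+|\beta|+\|\eps\|_{H^1}=o(1)$ as $\alpha\to0$. With $\e=\|\eps\|_*$ and $\mathcal LF=\lambda^2(-iE_0'(v),F'(v))$, we have
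\begin{gather}
\mathcal Lb\ge c\,\e^2+c\lambda^2E_0(v)_--C\lambda^2E_0(v)_+-C\Gamma(b),\label{v1}\\
|\mathcal L\log\mu+b|\le\tfrac18|b|+C\e^2.\label{v2}
\end{gather}
\end{lemma}
\begin{proof}
The first claims follow from Lemma \ref{lem:Q}(iii). Consider the local $H^1$ solution of the equation without noise starting from $v$ \cite{Caz03}. Then $\mathcal LF$ is the initial derivative of $F$ in the time $\dd s=\dd t/\lambda^2$. The function $U=R+\eps$ satisfies
\[
U_s=-i\mathcal S_b(U)+\sum_jm_j\mathcal A_jU
\]
with real coefficients $m_j$. The coefficient of $\Lambda$ is $m_\Lambda=\lambda_s/\lambda+b$. Write $\Gamma=\Gamma(b)$.

\emph{Modulation.} Differentiating \eqref{orth} gives
\begin{equation}\label{mod}
b_s\big[(\partial_bR,\zeta)-(\eps,\partial_b\zeta)\big]=(\mathcal S_b(U),i\zeta)+\sum_jm_j(\mathcal A_jU,\zeta).
\end{equation}
For any of the smooth, decaying test functions used here,
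\begin{equation}\label{lin}
(\mathcal S_b(U),i\zeta)=(L^0_+\eps_1+iL^0_-\eps_2,i\zeta|_{b=0})+O(|b|\e+\e^2+\Gamma).
\end{equation}
Hence $|b_s|+\sum|m_j|\le C(\e+\Gamma)$. For $\zeta=y_kR$ and $\zeta=i\partial_kR$, the main term in \eqref{lin} is $O(|b|\e)$, by \eqref{orth} and the identities $L^0_-(y_kQ)=-2\partial_kQ$ and $L^0_+\partial_kQ=0$. By parity, the coefficients of $\partial_k$ and $iy_k$ are therefore $o(1)\e+O(\Gamma)$.

\emph{The virial identity.} Take $\zeta=i\Lambda R$ in \eqref{mod}. The bracket equals $\frac14\|yQ\|^2+o(1)$. By \eqref{orth} we have $(U,\Lambda R)=(\Lambda U,i\Lambda R)=0$. So the generators $\Lambda$ and $i$ do not contribute, and $(\mathcal S_b(U),\Lambda R)=(E_0'(U),\Lambda R)$. The other generators contribute $o(1)\e^2+O(\Gamma)$.

We expand $(E_0'(U),\Lambda R)-2E_0(U)$ in $\eps$. By scaling,
\[
(E_0'(R),\Lambda R)=2E_0(R),\qquad E_0''(R)\Lambda R=(\Lambda+2)E_0'(R).
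\]
So the constant term vanishes and the linear term is $(\Lambda E_0'(R),\eps)$. Since $E_0'(R)=-R+ib\Lambda R+\Psi_b$, this equals $(\Lambda\Psi_b,\eps)=O(\Gamma)$ by \eqref{orth}. The quadratic term is $-\mathcal B(\eps)+O(|b|\e^2)$. The remaining terms are $O(\e^3+\int|\eps|^4)=o(1)\e^2$. Therefore
\begin{equation}\label{vir}
\big(\tfrac14\|yQ\|^2+o(1)\big)b_s=\mathcal B(\eps)-2E_0(U)+o(1)\e^2+O(\Gamma).
\end{equation}

The formula for $E_0'(R)$ also gives $2E_0(R)=(\Psi_b,\Lambda R)$ and $E_0(U)=-(\eps,R)+O(\e^2+\Gamma)$. Thus $(\eps_1,Q)=O(|E_0(U)|+\Gamma)+o(1)\e$. The other pairings in Lemma \ref{lem:Q}(iv) are $O(|b|\e)$ by \eqref{orth}. Since $E_0(U)=o(1)$, the spectral property yields
\[
\mathcal B(\eps)\ge c\,\e^2-o(1)|E_0(U)|-C\Gamma .
\]
Finally, \eqref{orth} shows that $U$ and $\eps$ have the same momentum, so
\[
\lambda^2E_0(v)=E_0(U)+\beta\cdot\operatorname{Im}\int\bar\eps\nabla\eps+\tfrac12|\beta|^2\|U\|^2\ge E_0(U)-C\|\eps\|^2\e^2 .
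\]
Inserting the last two bounds in \eqref{vir} proves \eqref{v1}.

\emph{The scale.} We have $I_s=2(U_s,|y|^2R)+2b_s(\eps,|y|^2\partial_bR)$. Since $L_-^0(|y|^2Q)=-4\Lambda Q$, the main term in \eqref{lin} is $O(|b|\e)$ for $\zeta=|y|^2R$. Moreover $(\Lambda R,|y|^2R)=-\|yR\|^2$, while $(\mathcal A_jR,|y|^2R)=0$ for the other generators. Hence
\[
I_s/(2I)=-m_\Lambda+O(|b|\e+\e^2+\Gamma).
\]
Adding $\lambda_s/\lambda=m_\Lambda-b$ gives \eqref{v2}, because $\e=o(1)$ and $\Gamma=o(|b|)$.
\end{proof}

\section{Blow-up in finite time}\label{sec:blowup}
We now transfer Lemma \ref{lem:virial} to \eqref{nls}, using a gauge that follows the scale of the solution. Let $\alpha_*=\alpha/2$. The constants below do not depend on $\alpha$, which is taken small enough in terms of them.

\begin{lemma}\label{lem:ode}
Let $u$ be a solution with $M\le M_*+\alpha_*$ and $E\le0$. Consider a time interval on which $D\ge K$ and $V\le D^2$. There are locally Lipschitz functions $b$ and $\mu$ on it, with $|b|=o(1)$ as $\alpha\to0$ and $\mu\sim1/D$, such that in the time $\dd s=\dd t/\mu^2$, almost everywhere,
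\begin{gather}
b_s\ge\Xi-C\Gamma(b),\qquad\text{where }\ \Xi=c_2\mu^2|E|-C_2\eta(\mu),\label{o1}\\
|(\log\mu)_s+b|\le\tfrac12|b|+C_1(b_s-\Xi).\label{o2}
\end{gather}
\end{lemma}
\begin{proof}
Let $N(t)$ be as in Proposition \ref{prop:local} and put
\[
\ell(t)^2=\inf_{t'}\big(N(t')^{-2}+|t-t'|\big).
\]
Then $\ell^2$ is $1$-Lipschitz, and that proposition gives $\ell\sim1/N\sim1/D$. Write $\eta=\eta(\ell)$ and define
\[
v=e^{-X_\ell}u,\qquad z=e^{X_\ell}u .
\]
Lemma \ref{lem:gauge} gives, for $K$ large,
\[
\|\nabla v\|\sim[v]_\ell\sim1/\ell,\qquad\|z-v\|+\|u-v\|\le C\eta,\qquad|E_0(v)-E|\le C\eta\ell^{-2}.
\]
So Lemma \ref{lem:virial} applies to $v$, with $\lambda\sim\ell$, and $z\in\mathcal T$.

Although $z$ is not in $H^1$, its time derivative is well behaved. Test \eqref{nls} with $e^{X_\ell}\psi$ and use \eqref{form}:
\[
i\langle\partial_tz,\psi\rangle=\int\Big(e^{2X_\ell}\nabla v\cdot\nabla\bar\psi+Z(X_\ell)e^{2X_\ell}v\bar\psi-e^{4X_\ell}|v|^2v\bar\psi+i\dot\ell\,(\partial_\ell X_\ell)z\bar\psi\Big).
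\]
Since $|\dot\ell/\ell|\le\ell^{-2}$ and $\|v\|_{L^6}^3\le C\ell^{-2}$, the bounds \eqref{g1} and \eqref{g2} give
\begin{equation}\label{forced}
|\langle\partial_tz+iE_0'(v),\psi\rangle|\le C\eta\,\ell^{-1}[\psi]_\ell .
\end{equation}

Define $b(t)=b(z(t))$ and $\mu(t)=\mu(z(t))$. They are determined by finitely many pairings of $z$ with smooth decaying functions. Hence they are locally Lipschitz, and $\frac{\dd}{\dd t}F(z)=(\partial_tz,F'(z))$ for $F\in\{b,\log\mu\}$. The function $v$ has mass at least $c$ in $B(x_0,\lambda)$, so $\langle x_0\rangle^\delta\le CV\le C\ell^{-2}$. We also have $|\langle E_0'(v),\psi\rangle|\le C\ell^{-2}(\|\psi\|+\ell\|\nabla\psi\|)$. Therefore \eqref{lip} and \eqref{forced} imply
\[
\lambda^2\frac{\dd}{\dd t}F(z)=\mathcal LF(v)+O(\eta).
\]
Moreover $b(v)=b+O(\eta)$, $\Gamma$ is Lipschitz, and $\mu/\lambda$ is close to $1$. So \eqref{v1} and \eqref{v2} become, for a suitable $C_2$,
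\[
b_s\ge c(\e^2+\eta)+\Xi-C\Gamma(b),\qquad|(\log\mu)_s+b|\le\tfrac14|b|+C(\e^2+\eta).
\]
The first inequality gives \eqref{o1}. Eliminating $\e^2+\eta$ and using $\Gamma(b)=o(|b|)$ gives \eqref{o2}.
\end{proof}

\begin{theorem}\label{thm:blowup}
There are deterministic constants $\alpha_*,C_*,C,c>0$ and a random $K$ such that almost surely the following holds. If $u_0\in\cE$ satisfies $M(u_0)\le M_*+\alpha_*$ and \eqref{crit}, then the solution blows up at a time $T\le C/|E(u_0)|$. For $t$ close to $T$,
\[
\frac{c}{\sqrt{T-t}}\le D(u(t))\le C\sqrt{\frac{\log|\log(T-t)|}{T-t}} .
\]
\end{theorem}
\begin{proof}
We work on the maximal forward interval on which $V<V(u_0)+1$. By \eqref{equiv} and the Gagliardo--Nirenberg inequality, $|E|\le CD^2+V+K'M$ for a random $K'$. If the constant $K$ in \eqref{crit} is large, this gives $CD^2\ge|E|/2$. So Lemma \ref{lem:ode} applies, and $\mu\le C|E|^{-1/2}$. We will see that $\int\mu\,\dd s\le C|E|^{-1/4}$. Since $V$ changes by at most $C\int D\,\dd t\le C\int\mu\,\dd s$, the interval is in fact the whole forward lifespan.

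Put $\rho=\mu e^{-C_1|b|}\sim\mu$. From \eqref{o2},
\begin{equation}\label{two}
(\log\mu-C_1b)_s\le-b+\tfrac12|b|-C_1\Xi,\qquad(\log\mu+C_1b)_s\ge-b-\tfrac12|b|+C_1\Xi .
\end{equation}
Let $A$ be a large constant and define $\mu_1$ by $\mu_1^2|E|=A\,\eta(\mu_1)$. By \eqref{crit}, we can make $\mu(0)/\mu_1$ as large as we wish by choosing $C_*$ large in terms of $A$.

\emph{Step 1: the energy dominates the noise.} As long as $\mu\ge\mu_1$, we have $\Xi\ge\frac12c_2\mu^2|E|$. Then \eqref{two} gives $-b(\log\rho)_s\ge b^2/2$ for both signs of $b$. With $q=b/\rho$, \eqref{o1} yields the Riccati inequality
\begin{equation}\label{ric}
q_s=\rho^{-1}\big(b_s-b(\log\rho)_s\big)\ge c\mu(|E|+q^2).
\end{equation}
Integrating the derivative of $\arctan(q/|E|^{1/2})$ gives $\int\mu\,\dd s\le C|E|^{-1/2}$. So this phase lasts a time $\int\mu^2\dd s\le C/|E|$. The solution is bounded in $\cE$ during it, and hence $\mu$ reaches $\mu_1$ at some first time $s_1$.

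By \eqref{ric}, $b$ changes sign at most once, from negative to positive, and $\rho$ increases while $b<0$. So there is $s_0<s_1$ with $\mu(s_0)\ge c\mu(0)$ and $b\ge0$ on $[s_0,s_1]$. The second inequality in \eqref{two} gives
\[
\tfrac32\int_{s_0}^{s_1}b\,\dd s\ge\log\frac{\mu(s_0)}{\mu_1}-C\ge\tfrac32 .
\]
By \eqref{ric}, $(q^2)_s\ge c|E|b$ on this interval. Hence $b(s_1)^2\ge c\mu_1^2|E|$, that is,
\begin{equation}\label{trap}
b>0,\qquad b^2\ge A_1\eta(\rho)
\end{equation}
at time $s_1$, with $A_1=cA$ as large as we wish.

\emph{Step 2: the collapse dominates the noise.} From now on we only use $\Xi\ge-C\eta$, where $\eta=\eta(\rho)$. While \eqref{trap} holds, \eqref{two} gives
\[
(\log\rho)_s\le-b/4,\qquad\text{hence}\qquad\eta_s\le-b\eta/8 .
\]
Together with \eqref{o1}, this shows
\[
\Big(\log\frac{b^2}\eta\Big)_s\ge b\Big(\frac18-\frac{C\Gamma(b)}{b^2}-\frac C{A_1}\Big)>0 .
\]
So \eqref{trap} persists. In particular $b\ge\rho^{1/2}$, and thus $\dd s\le-4\rho^{-3/2}\dd\rho$. It follows that
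\[
\int_{s\ge s_1}\mu\,\dd s\le C\mu_1^{1/2}\le C|E|^{-1/4},\qquad\int_{s\ge s_1}\mu^2\dd s\le C\mu_1^{3/2}\le C/|E| .
\]
This proves the bound on $\int\mu\,\dd s$ announced above, and shows that $T\le C/|E|$. Since $V$ stays bounded, Proposition \ref{prop:local} gives $D\ge c(T-t)^{-1/2}$ near $T$. In particular $\rho\to0$.

\emph{Step 3: the rate.} Let $g=b^2-\frac12A_1\eta$, so that $b^2/2\le g\le b^2$. For $A_1$ large,
\[
g_s\ge-Cb\,\Gamma(b)-Cb\eta+\tfrac1{16}A_1b\eta\ge-Cb\,e^{-c_1/\sqrt{2g}} .
\]
Therefore $(e^{c_1/(2\sqrt g)})_s\le Cb\le-4C(\log\rho)_s$. Integrating, we find $b\ge\sqrt g\ge c/\log|\log\rho|$ near $T$. Since $-\frac{\dd}{\dd t}\rho^2\ge cb$, this gives
\[
-\frac{\dd}{\dd t}\big(\rho^2\log|\log\rho|\big)\ge c,\qquad\text{so}\qquad\rho^2\log|\log\rho|\ge c(T-t).
\]
In particular $\rho\ge T-t$ near $T$, so that $\log|\log\rho|\le\log|\log(T-t)|$. The upper bound on $D\sim1/\rho$ follows.
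\end{proof}

\begin{corollary}\label{cor:sharp}
Almost surely, for each $m\in(M_*,M_*+\alpha_*)$ there is an open set of $\cE$, containing functions of mass $m$, from which all solutions blow up. Thus $M_*$ is the exact mass threshold for global existence. Theorem \ref{thm:blowup} is false if $C_*$ is replaced by a small enough positive constant, whatever the choice of $K$.
\end{corollary}
\begin{proof}
Let $u_0=\kappa e^{X_\ell}\ell^{-1}Q(\cdot/\ell)$, with $\kappa$ chosen so that the mass is $m$. As $\ell\to0$, Lemma \ref{lem:gauge} gives $D\sim1/\ell$, $V=O(1)$ and $\ell^2E\to\frac m2(1-m/M_*)<0$. So \eqref{crit} holds strictly for small $\ell$, and it holds in a neighbourhood of $u_0$. Solutions of mass below $M_*$ are global by Proposition \ref{prop:local}.

For the last claim, take the solitary waves of Theorem \ref{thm:waves} with the sign $+$ and $\omega\to\infty$. They are global solutions with mass in $(M_*,M_*+\alpha_*)$. They satisfy $D\to\infty$, $V=O(1)$ and $E\le-cD\sqrt{\log D}$.
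\end{proof}

\end{document}
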